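\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\EB}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\bff}{\mathbf f}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\GH}{\Gamma\backslash\HH}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

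\title{The distribution of Manin's iterated integrals in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F27, 60F05}

\begin{document}

\begin{abstract}
We determine the distribution of modular symbols, and of Manin's iterated integrals of every length, as the level tends to infinity. For almost all weight $2$ newforms $f$ of prime level $N$, the $N-1$ numbers $\int_{i\infty}^{a/N}f(z)dz$ are asymptotically Gaussian. The iterated integrals converge to iterated It\^o integrals of complex Brownian motion, uniformly over all denominators divisible by $N$. The main arithmetic input is a bound, with no loss of $N^\varepsilon$, for the fourth moment of the newforms at a generic point.
\end{abstract}

\maketitle

\section{Introduction}

Chen's iterated integrals \cite{Chen} refine the periods of one-forms by recording the order in which a path is traversed. Manin \cite{Manin06} applied them to cusp forms and obtained a noncommutative version of his modular symbols \cite{Manin72}. For cusp forms $f_1,\dots,f_l$ of weight $2$ for $\Gamma=\Gamma_0(N)$ they are
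\[
I_{z_0}^{z}(f_1,\dots,f_l)=\int_{z_0}^{z}f_1(z_1)\int_{z_0}^{z_1}f_2(z_2)\cdots\int_{z_0}^{z_{l-1}}f_l(z_l)\,dz_l\cdots dz_1 .
\]
We are concerned with $z_0=i\infty$ and $z=a/c$, where $c$ is a positive multiple of $N$ and $a$ is chosen uniformly from $(\Z/c\Z)^\times$. Let $V$ be the area of $\GH$. For a newform $f$ with first coefficient $1$ put
\[
\omega_f=\frac{V}{\langle f,f\rangle},\qquad \tilde f=\omega_f^{1/2}f,\qquad
Z_f(a/c)=\frac{1}{\sqrt{8\log c}}\int_{i\infty}^{a/c}\tilde f(z)\,dz,
\]
where $\langle f,f\rangle=\int_{\GH}\abs f^2dx\,dy$. For a fixed form the situation in length $1$ is now understood.

\begin{thm}[Kim--Lee {\cite[Cor.~C]{KimLee}}]\label{thm:fixed}
Fix $N$ and $f$. As $c\to\infty$, $Z_f(a/c)$ converges in distribution to the standard complex normal law, with density $\pi^{-1}e^{-\abs z^2}$.
\end{thm}

This settles a conjecture of Mazur and Rubin \cite{MazurRubin}. With an extra average over $c$ it is due to Petridis and Risager \cite{PR}; see also \cite{Nordentoft,LeeSun,BD}. With the same average, Matthes and Risager \cite{MR} computed all asymptotic moments of the iterated integrals and obtained a limit law in length $2$.

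In all these results the forms are fixed, and the denominator is arbitrarily large compared with the level. The symbols of most arithmetic interest lie at the other extreme. Goldfeld's conjecture on the size of modular symbols, which is tied to Szpiro's conjecture, concerns $c\le N^2$ \cite{Goldfeld}. For prime $N$ and $c=N$, the Fricke involution identifies our $N-1$ integrals, up to a common sign, with the values of $f$ on the Manin symbols $\{-1/a,0\}$. These are the coordinates of the Hecke eigenvector by which $f$ is computed in practice \cite{Cremona}. We know of no earlier limit law for them. In this paper we let the level grow and allow every denominator, down to $c=N$.

From now on $N$ is a large prime and $\F_N$ is the set of newforms of weight $2$ for $\Gamma_0(N)$.

\begin{thm}\label{thm:one}
There are sets $\mathcal G_N\subseteq\F_N$ with $\#\mathcal G_N/\#\F_N\to1$ and the following property. For any $f_N\in\mathcal G_N$ and any positive multiples $c_N$ of $N$, the random variable $Z_{f_N}(a/c_N)$ converges in distribution as $N\to\infty$ to the standard complex normal law. In particular this holds for $c_N=N$.
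\end{thm}

Thus almost every Hecke eigenvector has Gaussian coordinates in the Manin symbols. This may be compared with the Gaussian behaviour of eigenvectors of random regular graphs \cite{BS}; here the matrices are explicit.

We now pass to arbitrary length. Fix $r,l\ge1$, and let $\bw=w_1\cdots w_k$ run through the words of length $1\le\abs\bw=k\le l$ in the letters $1,\dots,r$. For $\bff=(f_1,\dots,f_r)\in\F_N^r$ write $I(\bw)=I(\tilde f_{w_1},\dots,\tilde f_{w_k})$, and let $\nu_{\bff,c}$ be the law of the vector
\[
\Big((8\log c)^{-\abs\bw/2}I_{i\infty}^{a/c}(\bw)\Big)_{\bw}.
\]
Let $B^1,\dots,B^r$ be independent complex Brownian motions with $\EB\abs{B^j_t}^2=t$. Put
\[
S_t(\bw)=\int_{t>t_1>\dots>t_k>0}dB^{w_1}_{t_1}\cdots dB^{w_k}_{t_k},
\]
and let $\nu$ be the law of $(S_1(\bw))_\bw$. We write $\dist$ for the bounded Lipschitz distance, which metrizes convergence in distribution.

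\begin{thm}\label{thm:main}
As $N\to\infty$ through the primes,
\[
\frac1{\#\F_N^r}\sum_{\bff\in\F_N^r}\ \sup_{c\equiv0\ (N)}\dist(\nu_{\bff,c},\nu)\longrightarrow0 .
\]
\end{thm}

Theorem \ref{thm:one} is the case $r=l=1$. The case $r=2$ allows us to exchange the roles of the form and the cusp.

\begin{cor}\label{cor:vertical}
Let $c_N$ be positive multiples of $N$. There are sets $\mathcal U_N\subseteq(\Z/c_N\Z)^\times$ of density tending to $1$ such that, for any $a_N\in\mathcal U_N$ and for $f$ chosen uniformly from $\F_N$, $Z_f(a_N/c_N)$ converges in distribution to the standard complex normal law.
\end{cor}

The random wave model \cite{Berry,ABL} predicts that the values of $y\tilde f(z)$ themselves become Gaussian. We prove this after integration along a geodesic arc whose length tends to infinity arbitrarily slowly. Let $\nu^{\rm arc}_{\bff,D}$ be the law of $\big((4D)^{-\abs\bw/2}I_{g(i)}^{g(ie^D)}(\bw)\big)_\bw$ for Haar random $g\in\Gamma\backslash\SL_2(\R)$.

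\begin{thm}\label{thm:arcs}
If $D_N\to\infty$, then the average over $\bff\in\F_N^r$ of $\sup_{D\ge D_N}\dist(\nu^{\rm arc}_{\bff,D},\nu)$ tends to $0$.
\end{thm}

\begin{rem}
The number $2\pi i\int_{i\infty}^{a/c}f(z)dz$ is the central value of the twist of $L(f,s)$ by $n\mapsto e(an/c)$. Similarly, iterated integrals are central values of twisted multiple $L$-functions \cite[Sec.~7]{MR}. Corollary \ref{cor:vertical} therefore gives the full limit law for the central value of a single additive twist over the family $\F_N$.
\end{rem}

\begin{rem}
The It\^o isometry gives $\EB\,S_1(\bw)\overline{S_1(\bw')}=\one_{\bw=\bw'}/\abs\bw!$. By the shuffle relations, $S_1(\bw)$ then has the moments found in \cite{MR} for orthonormal forms. As explained there, in length at least $3$ these need not determine a distribution. For $c=N$ the high moments over $\F_N$ also appear to be out of reach. Our proof needs no moment beyond the fourth.
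\end{rem}

\begin{rem}
As in \cite{KimLee}, we cut the geodesic from $i\infty$ to $a/c$ in the middle. To separate the halves we use their decorrelation theorem, quoted as Theorem \ref{thm:KL}. We replace each half by a Brownian path, a device familiar from the study of windings of geodesics \cite{LeJan,Franchi}. The problem is then to show that $y^2\abs{\tilde f}^2$ averages to $1$ along this path. For $c=N$ the path spends almost all its time in an embedded cusp region of vanishing relative area. So the ergodic theorem does not apply, and we need pointwise estimates.

These are supplied by Theorem \ref{thm:fourth}. Khayutin, Nelson and Steiner \cite{KNS} bounded the pointwise fourth moment by means of a theta kernel, with a loss of $N^\varepsilon$; see also Blomer \cite{Blomer}. Our path has length only about $\log N$, so we cannot afford this loss. From \cite{KNS} we borrow the kernel, the use of successive minima, and the idea of moving a fundamental domain by the Fricke involution. From Nelson \cite{Nelson} we borrow the splitting of the kernel into a unary and a ternary theta series. The loss is removed by using two fundamental domains at once. Where the unary factor is bounded, one of them leaves only diagonal terms. Where it is large, the other leads to a count of orthogonal pairs in a lattice, which we carry out without the divisor bound.
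\end{rem}

\begin{rem}
The theorems concern almost all forms of prime level and give no rate. In particular they say nothing about an individual elliptic curve, and hence nothing about Goldfeld's conjecture itself.
\end{rem}

\begin{rem}
Section \ref{sec:prelim} recalls the formal properties of iterated integrals and the large sieve. Section \ref{sec:theta} develops the theta kernel, and Section \ref{sec:fourth} uses it to estimate fourth moments. Section \ref{sec:brown} turns these estimates into a limit theorem along Brownian paths. The results stated above are proved in Section \ref{sec:distribution}.
\end{rem}

\section{Noncommutative modular symbols of prime level}\label{sec:prelim}

We write $z=x+iy$, $d\mu=y^{-2}dx\,dy$, $e(x)=e^{2\pi ix}$, and $\M(\phi)=V^{-1}\int_{\GH}\phi\,d\mu$. We have $V\asymp\#\F_N\asymp N$. The uniform average over $\F_N$ is denoted by $\E_f$. Since there are no cusp forms of weight $2$ and level $1$, the set $\F_N$ is an orthogonal basis of $S_2(\Gamma)$. For $f,f'\in\F_N$ put
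\[
f(z)=\sum_{n\ge1}\lambda_f(n)\sqrt n\,e(nz),\qquad
\rho_{f,f'}=y^2\tilde f\,\overline{\tilde f'},\qquad \rho_f=\rho_{f,f}.
\]
The $\lambda_f(n)$ are real, and $\M(\rho_{f,f'})=\one_{f=f'}$.

\subsection{Generating series}
Let $\mathbb G$ be the group of noncommutative polynomials in $X_1,\dots,X_r$ with constant term $1$, modulo words of length greater than $l$. We identify a vector indexed by words with an element of $\mathbb G$; in particular $S_t\in\mathbb G$. For $t>0$ put
\[
J_{z_0}^z[t]=1+\sum_\bw t^{-\abs\bw/2}I_{z_0}^z(\bw)X_\bw .
\]
Omitting $t$, we have \cite{Manin06}, \cite[Prop.~2.1]{MR}
\begin{equation}\label{eq:chen}
dJ_{z_0}^z=t^{-1/2}\sum_j\tilde f_j(z)\,dz\,X_jJ_{z_0}^z,\qquad
J_{z_1}^{z_2}J_{z_0}^{z_1}=J_{z_0}^{z_2},\qquad
J_{\gamma z_0}^{\gamma z}=J_{z_0}^z\quad(\gamma\in\Gamma).
\end{equation}
If $N\mid c$ and $ab\equiv-1\pmod c$, then $\begin{psmallmatrix}a&*\\c&-b\end{psmallmatrix}\in\Gamma$ maps $i\infty$ to $a/c$ and $(b+i)/c$ to $(a+i)/c$. Hence
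\begin{equation}\label{eq:halves}
J_{i\infty}^{a/c}=\big(J_{i\infty}^{(b+i)/c}\big)^{-1}J_{i\infty}^{(a+i)/c}.
\end{equation}

\subsection{Fundamental domains and the large sieve}
Let $\mathcal D$ be the standard fundamental domain for $\SL_2(\Z)$, and put $\sigma z=-1/z$, $W_Nz=-1/(Nz)$. Both
\begin{equation}\label{eq:domains}
\mathcal D\cup\bigcup_{j=0}^{N-1}\sigma(\mathcal D+j)
\qquad\text{and}\qquad
W_N\mathcal D\cup\bigcup_{j=0}^{N-1}\frac{\mathcal D+j}{N}
\end{equation}
are fundamental domains for $\Gamma$, the second being the image of the first under $W_N$. By \cite[Lemma 2.10]{Iwaniec}, every $\Gamma$-invariant $\phi\ge0$ satisfies
\begin{equation}\label{eq:cover}
\int_{y_0}^\infty\!\int_0^1\phi\,d\mu\le\Big(1+\frac{10}{Ny_0}\Big)V\M(\phi).
\end{equation}
In particular
\begin{equation}\label{eq:strip}
\int_{y_0}^{2y_0}\!\int_0^1\phi\,dx\,\frac{dy}y\ll\M(\phi)\qquad(y_0\le1/N).
\end{equation}
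Since $\int_0^1\abs{f(x+iy)}^2dx$ decreases in $y$, it follows that for every $f$
\begin{equation}\label{eq:lowhoro}
\int_0^1\rho_f(x+iy)\,dx\ll1\qquad(y\le1/N).
\end{equation}

\begin{lem}\label{lem:sieve}
For every rapidly decreasing sequence $(\beta_n)$,
\begin{equation}\label{eq:sieve}
\E_f\,\omega_f\Big|\sum_n\beta_n\lambda_f(n)\Big|^2\ll\sum_n\abs{\beta_n}^2\Big(1+\frac nN\Big)^2 .
\end{equation}
Moreover $\E_f\,\omega_f\ll1$, and $\E_f\,\rho_f(z)\ll1$ uniformly in $z\in\HH$.
\end{lem}

\begin{proof}
For $h=\sum b(n)e(nz)\in S_2(\Gamma)$, apply \eqref{eq:cover} to $y^2\abs h^2$ with $y_0=1/X$. This gives $\sum_{n\le X}\abs{b(n)}^2/n\ll(1+X/N)\langle h,h\rangle$. By duality, the left side of \eqref{eq:sieve} is $\ll(1+X/N)\sum\abs{\beta_n}^2$ when $\beta$ is supported on $n\le X$. A dyadic decomposition of $n>N$ and Cauchy--Schwarz give \eqref{eq:sieve}. Taking $\beta_n=\one_{n=1}$ gives the second claim. Finally
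\begin{equation}\label{eq:alpha}
yf(z)=\sum_n\alpha_n\lambda_f(n)e(nx),\qquad \alpha_n=y\sqrt n\,e^{-2\pi ny},
\end{equation}
so \eqref{eq:sieve} gives the third claim for $y\ge1/(2N)$. This suffices by \eqref{eq:domains}, because $\rho_f$ is invariant under $\Gamma$ and $W_N$.
\end{proof}

\section{A theta kernel}\label{sec:theta}

This section contains an explicit case of Shimizu's correspondence \cite{Shimizu}; compare \cite{KNS}. We include the short proofs.

For a real matrix $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ let $\norm\gamma^2=a^2+b^2+c^2+d^2$ and
\[
X(\gamma)=a+d+i(c-b),\qquad \Phi(\gamma)=X(\gamma)^2e^{-\pi\norm\gamma^2}.
\]
Put $g_z=y^{-1/2}\begin{psmallmatrix}y&x\\0&1\end{psmallmatrix}$ and $k_\theta=\begin{psmallmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{psmallmatrix}$. Then $X(k_\theta\gamma)=X(\gamma k_\theta)=e^{-i\theta}X(\gamma)$. For a lattice $\Lambda\subset M_2(\R)$ and $z,w,\tau=u+iv\in\HH$ define
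\[
\Theta^\Lambda(z,w;\tau)=v\sum_{\gamma\in\Lambda}\Phi\big(\sqrt v\,g_z^{-1}\gamma g_w\big)e(u\det\gamma).
\]
We use the lattices $\OO=\begin{psmallmatrix}\Z&\Z\\N\Z&\Z\end{psmallmatrix}$ and $\OO^*=\begin{psmallmatrix}\Z&N^{-1}\Z\\ \Z&\Z\end{psmallmatrix}$, and write $\Theta_z(\tau)=\Theta^{\OO}(z,z;\tau)$ and $\Theta^*_z(\tau)=\Theta^{\OO^*}(z,z;\tau)$. As a function of $z$, $\Theta^\OO(z,w;\tau)$ transforms under $\Gamma$ like $yf(z)$.

\begin{lem}\label{lem:symmetry}
We have $\Theta^\OO(z,w;\tau)=\Theta^\OO(\tau,w;z)$. In particular $\abs{\Theta_z(\tau)}$ is $\Gamma$-invariant in $\tau$. Moreover $\abs{\Theta_z(-1/\tau)}=N^{-1}\abs{\Theta_z^*(\tau)}$.
\end{lem}

\begin{proof}
Identify the rows of a matrix with $\alpha=a+ib$ and $\beta=c+id$. Then $X=\bar\alpha+i\bar\beta$ and $\det=\Im(\bar\alpha\beta)$. The Fourier transform with kernel $e(\Im(\bar\alpha\alpha'))$ sends $\bar\alpha^ke^{-\pi\abs\alpha^2}$ to $(-\bar\alpha')^ke^{-\pi\abs{\alpha'}^2}$, and hence $\Phi(\alpha,\beta)$ to $\Phi(-\alpha',\beta)$.

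If $\alpha,\beta$ are the rows of $\gamma g_w$, the general term of $\Theta^\Lambda(z,w;\tau)$ is
\[
v\,\Phi\big(\sqrt{v/y}\,(\alpha-x\beta),\sqrt{vy}\,\beta\big)\,e\big(u\Im(\bar\alpha\beta)\big).
\]
Its Fourier transform in $\alpha$, evaluated at $-\alpha'$, is therefore
\[
y\,\Phi\big(\sqrt{y/v}\,(\alpha'-u\beta),\sqrt{vy}\,\beta\big)\,e\big(x\Im(\bar\alpha'\beta)\big).
\]
Let $(\Lambda_1,\Lambda_2)$ denote the matrices whose rows lie in the plane lattices $\Lambda_1$ and $\Lambda_2$. If $\Lambda_1$ has covolume $q$, its dual under $\Im(\bar\alpha\alpha')$ is $q^{-1}\Lambda_1$. Poisson summation gives
\[
\Theta^{(\Lambda_1,\Lambda_2)}(z,w;\tau)=q^{-1}\Theta^{(q^{-1}\Lambda_1,\Lambda_2)}(\tau,w;z).
\]
For $\OO=(\Z^2,N\Z\times\Z)$ this is the first claim. Next, $\abs{\Theta_z(\sigma\tau)}=\abs{\Theta^\OO(\sigma\tau,z;z)}=\abs{\Theta^{\sigma^{-1}\OO}(\tau,z;z)}$. The formula applied to $\sigma^{-1}\OO=(N\Z\times\Z,\Z^2)$ gives the last claim.
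\end{proof}

For a compactly supported signed measure $\kappa$ on $\HH$ put $\Theta_\kappa=\int\Theta_z\,d\kappa(z)$.

\begin{prop}\label{prop:bessel}
We have $\displaystyle\E_f\,\omega_f^{-1}\Big|\int\rho_f\,d\kappa\Big|^2\ll\int_{\GH}\abs{\Theta_\kappa}^2d\mu$.
\end{prop}

\begin{proof}
Let $\phi(g)=(f|_2g)(i)$ on $\SL_2(\R)$, so that $\phi(g_z)=yf(z)$. We claim that
\begin{equation}\label{eq:shimizu}
\int_{\GH}\Theta^\OO(z,w;\tau)\,\overline{\phi(g_z)}\,d\mu(z)=8\,\phi(g_\tau)\,\overline{\phi(g_w)} .
\end{equation}
By Lemma \ref{lem:symmetry} this says that the inner product of $\Theta_z(\tau)$ with $vf(\tau)$ is $8y^2\abs{f(z)}^2=8\rho_f(z)/\omega_f$. The proposition then follows from Bessel's inequality.

To prove \eqref{eq:shimizu}, note that the Taylor expansion of $f|_2h$ in the disc model gives, for $g,h\in\SL_2(\R)$,
\begin{equation}\label{eq:meanvalue}
\frac1{2\pi}\int_0^{2\pi}\phi(hk_\theta g)e^{-2i\theta}d\theta=\frac{4\phi(h)}{X(g)^2},\qquad
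\int_0^{2\pi}\phi(hk_\theta g)e^{2i\theta}d\theta=0 .
\end{equation}
We unfold each orbit $\Gamma\gamma\subset\OO$, which is justified by the rapid decay of $f$. Let $n=\det\gamma$.

If $n=0$ and $\gamma\ne0$, then $\Phi(\sqrt v\,g^{-1}\gamma g_w)$ is left invariant in $g$ under the unipotent group of a cusp. The orbit contributes $0$ because $f$ is cuspidal. Also $\Phi(0)=0$.

If $n<0$, write $\gamma g_w=\sqrt{\abs n}\,h\begin{psmallmatrix}1&0\\0&-1\end{psmallmatrix}$, replace $g$ by $hk_\theta g$ and average over $\theta$. The second formula in \eqref{eq:meanvalue} shows that the orbit contributes $0$.

If $n>0$, write $\gamma g_w=\sqrt n\,h$ and do the same. We have $X(g^{-1})=\overline{X(g)}$ and $\norm{g^{-1}}^2=2\cosh s$, where $s$ is the distance from $i$ to $g(i)$. So the orbit contributes
\[
2v\,e(nu)\cdot4nv\,\overline{\phi(h)}\int_0^\infty e^{-2\pi nv\cosh s}\,2\pi\sinh s\,ds=8v\,e(n\tau)\,\overline{\phi(h)} .
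\]
The orbits with $N\nmid a$ define the $n$th Hecke operator, so over them $\phi(h)$ sums to $\lambda_f(n)\sqrt n\,\phi(g_w)$. The matrices with $N\mid a$ form a set stable under left multiplication by $\SL_2(\Z)$. Their sum therefore factors through the trace of $f$ to level $1$, which is zero. Summing over $n$ gives \eqref{eq:shimizu}.
\end{proof}

We now split off the trace. For a traceless matrix $\xi=\begin{psmallmatrix}p/2&b\\c&-p/2\end{psmallmatrix}$ put
\begin{equation}\label{eq:conj}
\xi_z=g_z^{-1}\xi g_z=\begin{pmatrix}p/2-cx&(b+px-cx^2)/y\\cy&cx-p/2\end{pmatrix},\qquad\abs\xi_z=\norm{\xi_z},
\end{equation}
and define
\[
L=\{\xi: p,b\in\Z,\ c\in N\Z\},\qquad L^*=\{\xi:p,c\in\Z,\ b\in N^{-1}\Z\}.
\]
The elements of $\OO$ are the matrices $t/2+\xi$ with $t\in\Z$, $\xi\in L$ and $t\equiv p\pmod2$. We have $X(t/2+\xi_z)=t+X(\xi_z)$, and the terms odd in $t$ cancel. Hence
\begin{equation}\label{eq:split}
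\Theta_z=v\sum_{j=0,1}\big(\vartheta_{j,2}\,\eta_{j,0}+\vartheta_{j,0}\,\eta_{j,2}\big),
\end{equation}
where
\[
\vartheta_{j,k}=\sum_{t\equiv j\,(2)}(\sqrt v\,t)^ke(t^2\tau/4),\qquad
\eta_{j,k}=\sum_{\substack{\xi\in L\\p\equiv j\,(2)}}\big(\sqrt v\,X(\xi_z)\big)^ke^{-\pi v\abs\xi_z^2}e(u\det\xi).
\]
The same holds for $\Theta_z^*$ with $L^*$ in place of $L$. In both cases the terms with $\xi=0$ sum to $\Theta^0=v\vartheta_{0,2}$, which does not depend on $z$.

Let $\hgt(\tau)=\max_{\gamma\in\SL_2(\Z)}\Im\gamma\tau$. By Jacobi's transformation formula, $v^{1/2}(\abs{\vartheta_{0,0}}^2+\abs{\vartheta_{1,0}}^2)$ is $\SL_2(\Z)$-invariant. Also $\vartheta_{j,2}$ is a constant multiple of $v\vartheta_{j,0}'$, which we bound by Cauchy's estimate on a disc of radius $v/2$. Thus
\begin{equation}\label{eq:jacobi}
\abs{\vartheta_{j,k}(\tau)}^2\ll\big(\hgt(\tau)/v\big)^{1/2}\qquad(k=0,2).
\end{equation}

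\section{Fourth moments of newforms}\label{sec:fourth}

Fix $0<\delta\le1/100$. In this section implied constants may depend on $\delta$, and $N$ is large in terms of $\delta$.

\subsection{Generic points}
We call $z\in\HH$ \emph{$\delta$-generic} if $\abs\xi_z\ge N^{\delta-1/2}$ for all nonzero $\xi\in L^*$. This property is $\Gamma$-invariant.

\begin{lem}\label{lem:generic}
If $1/(2N)\le y<N^{-1/2-\delta}$, the $x\in[0,1]$ for which $x+iy$ is not $\delta$-generic have measure $O(N^{-1/5})$. The points of $\GH$ that are not $\delta$-generic have area $O(N^{-1/5}V)$.
\end{lem}

\begin{proof}
Put $\epsilon=N^{\delta-1/2}$, and suppose that $\xi\in L^*$ satisfies $0<\abs\xi_z<\epsilon$. If $c=0$, then \eqref{eq:conj} forces $p=0$, and then $b=0$ since $1/(Ny)>\epsilon$. So $0<\abs c\le2N^{1/2+\delta}$ and $\abs{x-p/(2c)}<\epsilon/\abs c$.

The integer $m=-4N\det\xi$ satisfies $\abs m\le2N^{2\delta}$ and $m\equiv Np^2\pmod{4c}$. Given $m$ and $c$, this congruence has at most $\abs c^{1/2}N^{o(1)}$ solutions $p$ modulo $4c$, as $(N,4c)=1$. The measure in question is therefore at most
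\[
N^{2\delta+o(1)}\epsilon\sum_{1\le c\le2N^{1/2+\delta}}c^{-1/2}\le N^{-1/4+7\delta/2+o(1)}\ll N^{-1/5}.
\]
The second claim follows by integrating over the second domain in \eqref{eq:domains}.
\end{proof}

For $g\in\SL_2(\R)$ and $R\ge1$ let $\kappa_{g,R}$ be the uniform probability measure on a horocyclic segment of length $R$:
\[
\A_R\phi(g)=\int\phi\,d\kappa_{g,R}=\frac1R\int_0^R\phi\big(g(i+t)\big)\,dt .
\]
We abbreviate $\A_R\phi(g_z)=R^{-1}\int_0^R\phi(z+ty)\,dt$ to $\A_R\phi(z)$.

\begin{thm}\label{thm:fourth}
Let $z=g(i)$ be $\delta$-generic and let $1\le R\le N^{\delta/10}$. Then
\[
\E_f\,\omega_f^{-1}\rho_f(z)^2\ll1\qquad\text{and}\qquad\E_f\,\abs{\A_R\rho_f(g)-1}\ll R^{-1/4}.
\]
\end{thm}

We use the following facts from the geometry of numbers \cite[Ch.~VIII]{Cassels}. If a Euclidean lattice of rank $3$ has successive minima $m_1\le m_2\le m_3$, then $m_1m_2m_3$ is comparable to its covolume, $1/m_3$ is comparable to the first minimum of its dual, and for all $\varrho>0$
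\begin{equation}\label{eq:count}
\#\{\xi:0<\abs\xi\le\varrho\}+\sum_{\xi\ne0}e^{-\abs\xi^2/\varrho^2}\ll\frac\varrho{m_1}+\frac{\varrho^2}{m_1m_2}+\frac{\varrho^3}{m_1m_2m_3}.
\end{equation}
For the norm $\abs\cdot_z$, the lattices $L$ and $L^*$ have covolumes $\asymp N$ and $\asymp1/N$. The linear form $\xi'\mapsto\tr(\xi\xi')=pp'/2+bc'+b'c$ has norm $\abs\xi_z$, and the dual of $L$ under this pairing lies in $L^*$. Hence at a $\delta$-generic point the minima of $L$ satisfy $m_3\ll N^{1/2-\delta}$, and so
\begin{equation}\label{eq:minima}
m_1m_2\gg N^{1/2+\delta},\qquad m_1\gg N^{2\delta}.
\end{equation}

\subsection{The region of large height}

\begin{prop}\label{prop:high}
If $z$ is $\delta$-generic and $H\ge1$, the integral of $\abs{\Theta_z}^2$ over $\{\tau\in\GH:\hgt(\tau)>H\}$ is $O(H^{-1/2}+N^{-\delta})$.
\end{prop}

\begin{proof}
Write $\abs\cdot$ for $\abs\cdot_z$. By the first domain in \eqref{eq:domains} and Lemma \ref{lem:symmetry}, the integral equals
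\[
\int_H^\infty\!\int_0^1\abs{\Theta_z}^2\,\frac{du\,dv}{v^2}+\frac1{N^2}\int_H^\infty\!\int_0^N\abs{\Theta_z^*}^2\,\frac{du\,dv}{v^2}.
\]
For $v\ge1$ we have $\vartheta_{j,k}\ll1$ and $\Theta^0\ll e^{-v}$. By \eqref{eq:count} and \eqref{eq:minima}, also $\Theta_z\ll e^{-v}$. It remains to treat the terms of $\Theta_z^*$ with $\xi\ne0$.

For fixed parity of $p$, the numbers $\det\xi$ lie in one coset of $N^{-1}\Z$. Integration in $u$ therefore picks out the pairs $\xi,\xi'$ with $\det\xi=\det\xi'$, each with weight $\ll Nv^2e^{-2v(\abs\xi^2+\abs{\xi'}^2)}$. Put $\zeta=\xi+\xi'$ and $\zeta'=\xi-\xi'$. The condition becomes $\tr(\zeta\zeta')=0$, and we call such a pair orthogonal. After integrating in $v$ we are left with
\begin{equation}\label{eq:pairs}
\frac1N\sum\frac{e^{-H(\abs\zeta^2+\abs{\zeta'}^2)}}{\abs\zeta^2+\abs{\zeta'}^2},
\end{equation}
summed over the orthogonal pairs $(\zeta,\zeta')\ne(0,0)$ in $L^*$.

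Let $P(\varrho)$ be the number of these pairs with $\abs\zeta,\abs{\zeta'}\le\varrho$. It vanishes for $\varrho<\epsilon=N^{\delta-1/2}$. For $\varrho\ge\epsilon$, \eqref{eq:count} shows that $L^*$ has $O(\varrho^2\epsilon^{-2}+N\varrho^3)$ vectors of norm at most $\varrho$. So the pairs involving a vector longer than $N^\delta$ are negligible in \eqref{eq:pairs}, and for $\epsilon\le\varrho\le2N^\delta$
\begin{equation}\label{eq:inverse}
\sum_{0<\abs\zeta\le\varrho}\abs\zeta^{-2}\ll N\big(\varrho+N^{-2\delta}\log N\big).
\end{equation}

Let $\zeta_0=\begin{psmallmatrix}p/2&b/N\\c&-p/2\end{psmallmatrix}$ be a primitive vector of $L^*$ with $\abs{\zeta_0}\le2N^\delta$. By \eqref{eq:minima} it does not lie in $L$. So $N$ does not divide both $b$ and $c$, and $\gcd(Np,b,c)=1$. The image of $L^*$ under $\tr(\zeta_0\,\cdot)$ is generated by $p/2$, $b/N$ and $c/N$, so it is $N^{-1}\Z$ or $(2N)^{-1}\Z$. It follows that the plane lattice of vectors orthogonal to $\zeta_0$ has covolume $\asymp\abs{\zeta_0}$.

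A plane lattice of covolume $q$ has $O(1+s^2/q)$ primitive vectors of norm at most $s$. Summing dyadically over primitive $\zeta_0'$ orthogonal to $\zeta_0$, we find
\[
\sum_{\abs{\zeta_0}\le\abs{\zeta_0'}\le\varrho}\frac1{\abs{\zeta_0'}}\ll\frac{1+\varrho}{\abs{\zeta_0}} .
\]
Up to order, every orthogonal pair of nonzero vectors consists of multiples of such $\zeta_0,\zeta_0'$, and there are $O(\varrho^2/(\abs{\zeta_0}\abs{\zeta_0'}))$ choices of multiples. Including the pairs with one vector zero, we get from \eqref{eq:inverse}
\[
P(\varrho)\ll\varrho^2(1+\varrho)\sum_{0<\abs\zeta\le\varrho}\abs\zeta^{-2}\ll N\varrho^2(1+\varrho)\big(\varrho+N^{-2\delta}\log N\big).
\]
Summing over $\varrho=2^k\epsilon\le 2N^\delta$, we conclude that \eqref{eq:pairs} is
\[
\ll N^{-\delta}+\sum_\varrho e^{-H\varrho^2/4}(1+\varrho)\big(\varrho+N^{-2\delta}\log N\big)\ll H^{-1/2}+N^{-\delta}.\qedhere
\]
\end{proof}

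\subsection{The region of bounded height}
Let $1\le H\le N/2$. On $W_N\mathcal D$ we have $\hgt>N/2$. By the second domain in \eqref{eq:domains}, every point of $\GH$ with $\hgt\le H$ has a representative in
\[
\Omega_H=\{\tau:0\le u\le1,\ 1/(2N)\le v\le H,\ \hgt(\tau)\le H\}.
\]
Let $d(w,w')$ denote hyperbolic distance.

\begin{prop}\label{prop:low}
Let $z=g(i)$ be $\delta$-generic. Let $\kappa$ be the point mass at $z$, or $\kappa_{g,R}$ with $R\le N^{\delta/10}$. Then
\[
\int_{\Omega_H}\abs{\Theta_\kappa-\Theta^0}^2d\mu\ll H^{1/2}\Big(N^{-\delta/2}+\iint e^{-d(w,w')}d\kappa(w)d\kappa(w')\Big).
\]
\end{prop}

\begin{proof}
By \eqref{eq:split} and \eqref{eq:jacobi}, the left side is
\[
\ll H^{1/2}\sum_{j,k}\int_{1/(2N)}^H\int_0^1\abs{\eta'_{j,k}}^2\,du\,\frac{dv}{\sqrt v},
\]
where $\eta'_{j,k}$ is the $\kappa$-average of $\eta_{j,k}$ with the term $\xi=0$ removed. The norm $\abs\cdot_{w'}$ has principal values $1,e^{\pm d(w,w')}$ with respect to $\abs\cdot_w$. So $\abs\xi_w\ge N^{-\delta/4}\abs\xi_z$ for $w$ in the support of $\kappa$, and every such $w$ is $\delta/2$-generic.

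If $\abs\xi_z\ge\frac12N^{1/2+\delta}$, then $v\abs\xi_w^2\ge N^\delta$. By \eqref{eq:count} these terms contribute $O(N^{-10})$ to $\eta_{j,k}'$.

Now let $\xi,\xi'\in L$ be shorter than this, with $\det\xi=\det\xi'$. Since $-4\det\xi\equiv p^2\pmod N$ and $N$ is prime, we have $p\equiv\pm p'\pmod N$. Then $\xi\mp\xi'$ lies in $NL^*$ and has norm less than $N^{1/2+\delta}$. As $z$ is $\delta$-generic, $\xi'=\pm\xi$. Parseval's identity now gives
\[
\int_0^1\abs{\eta'_{j,k}}^2du\ll N^{-20}+\iint\sum_{0\ne\xi\in L}e^{-v(\abs\xi_w^2+\abs\xi_{w'}^2)}d\kappa(w)d\kappa(w').
\]
For the norm $(\abs\xi_w^2+\abs\xi_{w'}^2)^{1/2}$, the lattice $L$ has covolume $\asymp Ne^{d(w,w')}$, and its minima satisfy \eqref{eq:minima} with $\delta/2$ in place of $\delta$. By \eqref{eq:count} the inner sum is
\[
\ll\frac{v^{-1/2}}{N^\delta}+\frac{v^{-1}}{N^{1/2+\delta/2}}+\frac{v^{-3/2}}{Ne^{d(w,w')}}.
\]
Integration in $v$ completes the proof.
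\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourth}]
By \eqref{eq:jacobi} we have $\int_{\Omega_1}\abs{\Theta^0}^2d\mu\ll1$. Propositions \ref{prop:high} and \ref{prop:low} with $H=1$ therefore give $\int_{\GH}\abs{\Theta_z}^2d\mu\ll1$. The first claim follows from Proposition \ref{prop:bessel}.

For the second, let $g'(i)$ be another $\delta$-generic point, and put $\kappa=\kappa_{g,R}-\kappa_{g',R}$. The term $\Theta^0$ cancels in $\Theta_\kappa$. Since $e^{d(i,i+t)}\asymp1+t^2$, the double integral in Proposition \ref{prop:low} is $O(1/R)$ for each segment. Proposition \ref{prop:high} applies, with $\delta/2$, at every point of the two segments. Taking $H=R$ we obtain
\[
\int_{\GH}\abs{\Theta_\kappa}^2d\mu\ll H^{-1/2}+H^{1/2}\big(R^{-1}+N^{-\delta/2}\big)\ll R^{-1/2}.
\]
By Proposition \ref{prop:bessel}, Cauchy--Schwarz and $\E_f\,\omega_f\ll1$,
\[
\E_f\,\abs{\A_R\rho_f(g)-\A_R\rho_f(g')}\ll R^{-1/4}.
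\]
Now average over $g'\in\Gamma\backslash\SL_2(\R)$. By right invariance of Haar measure, the mean of $\A_R\rho_f(g')$ is $\M(\rho_f)=1$. By Lemmas \ref{lem:sieve} and \ref{lem:generic}, the $g'$ for which $g'(i)$ is not $\delta$-generic contribute $O(N^{-1/5})$.
\end{proof}

\subsection{Closed horocycles}
There are no generic points above height $N^{-1/2}$. This is exactly the range in which the large sieve controls a fourth moment. Put
\[
\mathcal Y=[N^{-1},N^{-1/2-\delta})\cup[N^{-1/2},N^{-\delta}],
\]
and for $K\ge1$ let $e_f=\rho_f\one_{\rho_f>K\omega_f}$.

\begin{prop}\label{prop:horo}
Let $y\in\mathcal Y$, $1\le K\le N^{1/5}$ and $1\le R\le N^{\delta/10}$. Then
\begin{enumerate}[label=(\roman*)]
\item $\E_f\int_0^1e_f(x+iy)\,dx\ll1/K$ and $\E_f\,\M(e_f)\ll1/K$;
\item $\E_f\int_0^1\abs{\A_R\rho_f(x+iy)-1}\,dx\ll R^{-1/4}$;
\item $\E_f\E_{f'}\abs{\A_R\rho_{f,f'}(x+iy)}\ll R^{-1/2}$ for every $x$.
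\end{enumerate}
\end{prop}

\begin{proof}
We have $e_f\le\rho_f^2/(K\omega_f)$. Use Theorem \ref{thm:fourth} at generic points, and Lemmas \ref{lem:sieve} and \ref{lem:generic} elsewhere. This gives the bound for $\M(e_f)$, and it gives (i) and (ii) for $y<N^{-1/2-\delta}$.

Let $N^{-1/2}\le y\le N^{-\delta}$. By \eqref{eq:alpha}, $\rho_f=\omega_f\sum_hC_h(y)e(hx)$, where $C_{-h}=C_h$. For $h\ge0$ the Hecke relations give
\[
C_h(y)=\sum_n\alpha_n\alpha_{n+h}\lambda_f(n)\lambda_f(n+h)
=\sum_{\substack{d\mid h\\N\nmid d}}\ \sum_{n\equiv0\,(d)}\alpha_n\alpha_{n+h}\lambda_f\Big(\frac{n(n+h)}{d^2}\Big).
\]
Since $y^2\ge1/N$, we have $\alpha_n^2\alpha_{n+h}^2(1+n(n+h)/N)^2\ll y^2e^{-2(n+h)y}$. For $h\ge1$ we apply \eqref{eq:sieve} to each $d$ and obtain
\[
\E_f\,\omega_f\abs{C_h(y)}^2\ll ye^{-2hy}\Big(\sum_{d\mid h}d^{-1/2}\Big)^2 .
\]
The last factor is bounded on average over $h$. The operator $\A_R$ multiplies $e(hx)$ by $O(\min(1,1/(R\abs hy)))$. Hence the terms with $h\ne0$ contribute $O(1)$ to $\E_f\,\omega_f^{-1}\int_0^1\rho_f^2\,dx$ and $O(1/R)$ to $\E_f\,\omega_f^{-1}\int_0^1(\A_R\rho_f)^2dx$. By Cauchy--Schwarz they contribute $O(R^{-1/2})$ to (ii).

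For $h=0$ we have $C_0(y)=\sum_k\beta_k(y)\lambda_f(k^2)$ with $\beta_k(y)=\sum_{N\nmid d}\alpha_{dk}^2$. Comparison with an integral shows that, for any $y\ge1/N$,
\[
\beta_k(y)=\frac1{16\pi^2k}+O(y),\qquad\beta_k(y)\ll\frac{e^{-ky}}k .
\]
Thus \eqref{eq:sieve} gives $\E_f\,\omega_f\abs{C_0(y)}^2\ll1$, which completes (i). With $y'=N^{-3/5}$ it also gives
\[
\E_f\,\omega_f\abs{C_0(y)-C_0(y')}^2\ll\sum_k\min(y,k^{-1})^2e^{-2ky'}\Big(1+\frac{k^2}N\Big)^2\ll y+N^{-1/5}.
\]
At height $y'$ we already know (ii). Taking $R=N^{\delta/10}$ there yields $\E_f\abs{\omega_fC_0(y')-1}\ll N^{-\delta/40}$. The same bound follows at height $y$, and this completes (ii).

For (iii), fix $f$ and $z=x+iy$. Let $\psi$ be the function on $\R/\Z$ that equals $(Ry)^{-1}y\tilde f(x'+iy)$ for $x'\in[x,x+Ry]$ and vanishes elsewhere. Then
\[
\A_R\rho_{f,f'}(z)=\omega_{f'}^{1/2}\sum_n\alpha_n\hat\psi(n)\lambda_{f'}(n).
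\]
As $\alpha_n^2(1+n/N)^2\ll y$, \eqref{eq:sieve} and Parseval's identity give
\[
\E_{f'}\abs{\A_R\rho_{f,f'}(z)}^2\ll y\norm\psi_2^2=R^{-1}\A_R\rho_f(z).
\]
Now average over $f$ using Lemma \ref{lem:sieve}.
\end{proof}

\section{Limits of conformal martingales}\label{sec:brown}

Let $z_t=x_t+iy_t$ be hyperbolic Brownian motion, with generator $\frac12\Delta=\frac12y^2(\partial_x^2+\partial_y^2)$. We start it at $x_0+i$ with $x_0$ uniform in $[0,1]$, and write $\EB$ for the expectation. For $Y>1$ let $T_Y$ be the first time at which $y_t=1/Y$. Then $x_{T_Y}$ is uniform modulo $1$. Since $\log y_t+t/2$ is a real Brownian motion,
\begin{equation}\label{eq:time}
T_Y/(2\log Y)\to1\quad\text{in probability as }Y\to\infty.
\end{equation}
The Green function with respect to $\mu$ is $G(z,z')=\pi^{-1}\log\abs{(z-\bar z')/(z-z')}$, and $\int_\R G(z,z')\,dx'=2\min(y,y')$. So for $1$-periodic $\phi$,
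\begin{equation}\label{eq:green}
\EB\int_0^{T_Y}\abs{\phi(z_t)}\,dt\le\norm\phi_Y:=2\int_{1/Y}^\infty\!\int_0^1\abs\phi\min(1,y)\,d\mu .
\end{equation}

\subsection{Quadratic variation}
For $\bff\in\F_N^r$ put
\[
\mathcal E(\bff)=\sup_{Y\ge N}\ \max_{j,k}\ \frac1{\log Y}\,\EB\sup_{t\le T_Y}\Big|\int_0^t\big(\rho_{f_j,f_k}(z_s)-\one_{j=k}\big)ds\Big| .
\]

\begin{prop}\label{prop:qv}
For every $\varepsilon>0$, the proportion of $\bff\in\F_N^r$ with $\mathcal E(\bff)>\varepsilon$ tends to $0$ as $N\to\infty$.
\end{prop}

\begin{proof}
Fix $\delta$, $K$ and $R$. Discarding a proportion $O(1/K)+o(1)$ of the tuples, we may assume that the $f_j$ are distinct and that $\omega_{f_j}\le K$. Fix $j,k$, and write
\[
\rho=\rho_{f_j,f_k},\qquad\phi=\rho-\one_{j=k}=\rho-\M(\rho).
\]
Let $\rho^\flat$ be $\rho$ composed with the nearest point projection of $\C$ onto the disc of radius $K^2$. It is $\Gamma$-invariant and locally Lipschitz. As $\abs\rho\le\max(\rho_{f_j},\rho_{f_k})$, we have $\abs{\rho-\rho^\flat}\le e_{f_j}+e_{f_k}$.

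Let $\chi$ be a fixed smooth function of $Ny$ with values in $[0,1]$, equal to $1$ for $y\le1/N$ and to $0$ for $y\ge2/N$. Put $\chi_1=(1-\chi)\one_{y\in\mathcal Y}$. Then $\phi=\phi_0+\phi_1+\phi_2$, where
\[
\phi_1=\chi_1\,(1-\A_R)\rho^\flat,\qquad\phi_2=\chi\,\big(\rho^\flat-\M(\rho^\flat)\big),
\]
\[
\phi_0=(1-\chi-\chi_1)\phi+\chi_1\A_R\phi+\chi_1(1-\A_R)(\rho-\rho^\flat)+\chi\big(\rho-\rho^\flat-\M(\rho-\rho^\flat)\big).
\]

\emph{The function $\phi_0$ is small.} Its first term is supported on the heights $y\ge1/N$ outside $\mathcal Y$. By Lemma \ref{lem:sieve}, its norm \eqref{eq:green} is $O(1+\delta\log N)$ on average over $\bff$, with an absolute constant. By Proposition \ref{prop:horo}, the next two terms have norm $O_\delta((R^{-1/4}+K^{-1})\log N)$ on average. These three norms do not depend on $Y\ge N$. By \eqref{eq:strip}, the last term has norm $O(\M(e_{f_j}+e_{f_k})\log Y)$. Hence the average over $\bff$ of $\sup_{Y\ge N}\norm{\phi_0}_Y/\log Y$ is
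\begin{equation}\label{eq:small}
O(\delta)+O_\delta(R^{-1/4}+K^{-1})+o(1).
\end{equation}

\emph{The function $\phi_1$ oscillates horizontally.} We have $\phi_1=y\,\partial_x\Xi$, where
\[
\Xi(z)=-\chi_1(y)\int_0^R(1-t/R)\rho^\flat(z+ty)\,dt,\qquad\abs\Xi\le K^2R.
\]
Let $U_1(z)=\int G(z,z')\phi_1(z')\,d\mu(z')$. Integration by parts in $x'$ gives
\[
\abs{U_1(z)}\le K^2R\int_0^\infty\frac2\pi\log\Big|\frac{y+y'}{y-y'}\Big|\,\frac{dy'}{y'}\ll K^2R .
\]
Put $A_t=\int_0^t\phi_1(z_s)ds$. The function $\phi_1$ is bounded by $2K^2$ and supported in $1/N\le y\le1$. So the Markov property gives
\[
\EB\abs{A_\infty}^2=2\Re\,\EB\int_0^\infty\phi_1(z_s)\overline{U_1(z_s)}\,ds\ll K^4R\log N.
\]
Moreover $A_t+U_1(z_t)$ is the martingale with terminal value $A_\infty$. By Doob's inequality, $\EB\sup_t\abs{A_t}\ll_{K,R}\sqrt{\log N}$.

\emph{The function $\phi_2$ is controlled by the spectral gap.} By Selberg's theorem \cite{Selberg}, the spectrum of $-\Delta$ on functions of mean zero in $L^2(\GH)$ lies in $[3/16,\infty)$. So $\rho^\flat-\M(\rho^\flat)=\frac12\Delta\psi$ for a $\Gamma$-invariant $\psi$ with $\M(\abs\psi^2+\abs{\nabla\psi}^2)\ll K^4$. By elliptic regularity $\psi$ is $C^2$.

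Let $U=\chi\psi$, which is bounded on $y\ge1/Y$ and vanishes at $z_0$. It\^o's formula gives
\[
\int_0^t\phi_2(z_s)\,ds=U(z_t)-M_t-\int_0^t\big(\nabla\chi\cdot\nabla\psi+\tfrac12\psi\Delta\chi\big)(z_s)\,ds,
\]
where $M$ is a martingale up to time $T_Y$ with $d\langle M,\overline M\rangle=\abs{\nabla U}^2dt$. The last integrand is supported in $1/N\le y\le2/N$, so its norm is $O(K^2)$ by \eqref{eq:strip}. Again by \eqref{eq:strip},
\[
Q:=\big\lVert\,\abs U^2+\abs{\nabla U}^2+\abs{\Delta U}^2\big\rVert_Y\ll K^4\log Y .
\]
Doob's inequality gives $\EB\sup_{t\le T_Y}\abs{M_t}^2\ll Q$. Put $Q'=\EB\sup_{t\le T_Y}\abs{U(z_t)}^2<\infty$. It\^o's formula for $\abs U^2$ and the Burkholder--Davis--Gundy inequality give $Q'\ll Q+\sqrt{QQ'}$, and so $Q'\ll Q$. Altogether
\[
\EB\sup_{t\le T_Y}\Big|\int_0^t\phi_2(z_s)\,ds\Big|\ll K^2\sqrt{\log Y}.
\]

Thus $\phi_1$ and $\phi_2$ contribute $o(1)$ to $\mathcal E(\bff)$, and by \eqref{eq:green} the contribution of $\phi_0$ is bounded on average by \eqref{eq:small}. Apply Markov's inequality, and let first $N\to\infty$, then $K,R\to\infty$, and finally $\delta\to0$.
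\end{proof}

\subsection{Convergence along the path}
By Proposition \ref{prop:qv} and Lemma \ref{lem:sieve}, there are sets $\mathcal G_N^{(r)}\subseteq\F_N^r$ of density tending to $1$ on which $\mathcal E(\bff)\to0$ uniformly and $\omega_{f_j}\le\sqrt{\log N}$ for all $j$. We call a sequence of triples $(N,\bff,c)$ \emph{admissible} if $N\to\infty$, $\bff\in\mathcal G_N^{(r)}$ and $N\mid c$. For such a triple put
\[
J(z)=J_{i\infty}^z[8\log c].
\]
This is a $1$-periodic function of $z$.

\begin{prop}\label{prop:half}
Let $0<\theta<1$. Along every admissible sequence, $\big(J(z_{T_{c^\theta}}),J(z_{T_c})\big)$ converges in distribution to $(S_{\theta/2},S_{1/2})$.
\end{prop}

\begin{proof}
For $s\ge0$ put $t(s)=\min(4s\log c,T_c)$ and
\[
M^j_s=(8\log c)^{-1/2}\int_{z_0}^{z_{t(s)}}\tilde f_j(z)\,dz .
\]
Since the $f_j$ are holomorphic, these are continuous martingales with $\langle M^j,M^k\rangle=0$ and
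\[
\langle M^j,\overline{M^k}\rangle_s=\frac1{4\log c}\int_0^{t(s)}\rho_{f_j,f_k}(z_t)\,dt .
\]
By admissibility and \eqref{eq:time}, this bracket is bounded in mean and tends in probability to $\one_{j=k}\min(s,\frac12)$. The martingale central limit theorem \cite[Thm.~7.1.4]{EK} shows that $M$ converges in law, locally uniformly in $s$, to $B_{\min(s,1/2)}$. As the brackets are bounded in mean, repeated use of \cite[Thm.~2.2]{KP} shows that the iterated It\^o integrals of $M$ converge jointly, as processes, to $S_{\min(s,1/2)}$.

It\^o's formula has no correction term for holomorphic functions. So by \eqref{eq:chen} these It\^o integrals are exactly the coefficients of $J_{z_0}^{z_{t(s)}}[8\log c]$. Finally $J(z_0)\to1$ uniformly, because $\abs{\lambda_f(n)}$ is at most the number of divisors of $n$ and $\omega_{f_j}=o(\log c)$. The claim follows from \eqref{eq:chen} and \eqref{eq:time}.
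\end{proof}

\section{Distributions in the level aspect}\label{sec:distribution}

Let $a$ be uniform in $(\Z/c\Z)^\times$, write $\E_a$ for the average, and define $b$ by $ab\equiv-1\pmod c$. The following statement involves no modular forms, and in particular no level.

\begin{thm}[Kim--Lee {\cite[Thm.~D]{KimLee}}]\label{thm:KL}
Fix $0<\theta<1$. Let $F_1,F_2:\R/\Z\to\C$ depend on $c$, with supremum $O(1)$ and total variation $O(c^\theta)$. Then, as $c\to\infty$,
\[
\E_a\,F_1(a/c)F_2(b/c)-\E_aF_1(a/c)\cdot\E_aF_2(b/c)\to0 .
\]
\end{thm}

Their proof adapts Shkredov's method for prime moduli \cite{Shkredov} by means of Zhang's expansion theorem \cite{Zhang}. We apply it only to functions with derivative $O(c^\theta)$. For such functions and prime $c$, which includes $c=N$, it also follows from the incidence bound \cite[Lemma 4]{MMS}, applied to level sets with an interval of length $c^{(1-\theta)/2}$.

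\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:main}]
It suffices to show that $\nu_{\bff,c}\to\nu$ along every admissible sequence. Let $\Psi$ be a bounded continuous function on $\mathbb G$, and put $F(x)=\Psi(J(x+i/c))$. By Proposition \ref{prop:half}, $\int_0^1F\,dx\to\EB\,\Psi(S_{1/2})$.

\emph{Smoothing.} Fix $0<\theta<1$. Let $F^\theta$ be the convolution of $F$ with the Cauchy density of scale $c^{-\theta}-c^{-1}$. Its derivative is $O(c^\theta)$, and $F^\theta(x_{T_{c^\theta}})$ is the conditional expectation of $F(x_{T_c})$ given the path up to time $T_{c^\theta}$. The Fourier multipliers of this convolution lie in $[0,1]$. Using this, and then the minimizing property of conditional expectation, we get
\[
\norm{F-F^\theta}_2^2\le\norm F_2^2-\norm{F^\theta}_2^2
\le\EB\,\big|\Psi(J(z_{T_c}))-\Psi(J(z_{T_{c^\theta}}))\big|^2 .
\]
By Proposition \ref{prop:half}, the right side tends to $\varepsilon(\theta)^2:=\EB\abs{\Psi(S_{1/2})-\Psi(S_{\theta/2})}^2$. Clearly $\varepsilon(\theta)\to0$ as $\theta\to1$.

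\emph{Passing to reduced fractions.} Let $H=\lceil(\log c)^{1/4}\rceil$, and put $x=(a+s)/c$ with $s$ uniform in $[0,H]$ and independent of $a$. Hausman and Shapiro \cite{HS} (see also \cite{MV}) proved that
\[
\sum_{n\bmod c}\Big(\#\{1\le j\le H:(n+j,c)=1\}-\frac{H\varphi(c)}c\Big)^2\le H\varphi(c).
\]
So the density of $x$ modulo $1$ has mean square distance at most $c/(H\varphi(c))$ from $1$. This tends to $0$, since $c/\varphi(c)\ll\log\log c$. In particular $J(x+i/c)$ is tight.

By \eqref{eq:lowhoro} and Cauchy--Schwarz,
\[
\E_a\int_{a/c}^{(a+H)/c}\abs{\tilde f_j(x'+i/c)}\,dx'\ll\frac{Hc}{\varphi(c)}=o\big(\sqrt{\log c}\big).
\]
Hence $J_{(a+i)/c}^{x+i/c}[8\log c]\to1$ in probability, and so $F(a/c)-F(x)\to0$ in probability. Also $F^\theta(a/c)-F^\theta(x)\ll Hc^{\theta-1}\to0$. We conclude that
\begin{equation}\label{eq:discrete}
\E_aF(a/c)\to\EB\,\Psi(S_{1/2}),\qquad\limsup\,\E_a\abs{F(a/c)-F^\theta(a/c)}\le\varepsilon(\theta).
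\end{equation}
The same holds with $b$ in place of $a$.

\emph{Joining the halves.} Let $F_1,F_2$ arise in this way from $\Psi_1,\Psi_2$. Apply Theorem \ref{thm:KL} to $F_1^\theta$ and $F_2^\theta$, use \eqref{eq:discrete}, and let $\theta\to1$. This gives
\[
\E_a\,F_1(a/c)F_2(b/c)\to\EB\,\Psi_1(S_{1/2})\cdot\EB\,\Psi_2(S_{1/2}).
\]
So $J((a+i)/c)$ and $J((b+i)/c)$ converge jointly to independent copies $S$ and $S'$ of $S_{1/2}$. By \eqref{eq:halves}, $\nu_{\bff,c}$ converges to the law of $S'^{-1}S$.

Since $\langle B^j,B^k\rangle=0$, the iterated It\^o integrals of $B$ agree with the Stratonovich ones. They therefore obey the usual rules for reversing and concatenating paths. A reversed Brownian path is again Brownian, so $S'^{-1}$ has the law of $S_{1/2}$, and $S'^{-1}S$ has the law of $S_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vertical}]
Let $\Psi:\C\to\R$ be bounded and Lipschitz, with mean zero for the standard complex normal law. Theorem \ref{thm:main} with $r=2$ and $l=1$ gives
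\[
\E_a\big(\E_f\Psi(Z_f(a/c_N))\big)^2=\E_f\E_{f'}\E_a\,\Psi(Z_f(a/c_N))\Psi(Z_{f'}(a/c_N))\to0 .
\]
Apply Chebyshev's inequality to a countable convergence-determining family of such $\Psi$, and use a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arcs}]
Take $\delta=1/100$, and choose $K=K_N\to\infty$ with $K\le N^{1/5}$ and $K^4=o(D_N)$. By Lemma \ref{lem:sieve} and Proposition \ref{prop:horo}(i), we may restrict to tuples of distinct forms with $\omega_{f_j}\le K$ and $\M(e_{f_j})\le K^{-1/2}$.

Start $z_t$ at a uniformly distributed point of a fundamental domain, so that it is stationary on $\GH$. Define $\rho^\flat$ and $\psi$ as in the proof of Proposition \ref{prop:qv}. It\^o's formula for $\psi$ and stationarity give
\[
\EB\,\Big|\int_0^t\big(\rho_{f_j,f_k}(z_s)-\one_{j=k}\big)ds\Big|\ll tK^{-1/2}+K^2(1+\sqrt t).
\]
So along any sequence with $D\ge D_N$, the brackets of the martingales $(4D)^{-1/2}\int_{z_0}^{z_{2Ds}}\tilde f_j\,dz$ converge in mean to those of $B_s$. As in Proposition \ref{prop:half}, the process $J_{z_0}^{z_{2Ds}}[4D]$ converges in law to $S_s$.

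Let $T$ be the exit time from the disc of radius $D$ about $z_0$. The radial drift of $z_t$ tends to $1/2$, so $T/(2D)\to1$ in probability. Hence $J_{z_0}^{z_T}[4D]$ converges in law to $S_1$. By rotation invariance, the pair $(z_0,z_T)$ has the same law modulo $\Gamma$ as $(g(i),g(ie^D))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} M. Ab\'ert, N. Bergeron, and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem{BS} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. \textbf{47} (2019), 1677--1725.

\bibitem{Berry} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A \textbf{10} (1977), 2083--2091.

\bibitem{BD} S. Bettin and S. Drappeau, \emph{Limit laws for rational continued fractions and value distribution of quantum modular forms}, Proc. Lond. Math. Soc. \textbf{125} (2022), 1377--1425.

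\bibitem{Blomer} V. Blomer, \emph{On the $4$-norm of an automorphic form}, J. Eur. Math. Soc. \textbf{15} (2013), 1825--1852.

\bibitem{Cassels} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{Chen} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977), 831--879.

\bibitem{Cremona} J. E. Cremona, \emph{Algorithms for modular elliptic curves}, second ed., Cambridge University Press, 1997.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov processes: characterization and convergence}, Wiley, 1986.

\bibitem{Franchi} J. Franchi, \emph{Asymptotic homology of the quotient of $PSL_2(\R)$ by a modular group}, arXiv:math/0611866.

\bibitem{Goldfeld} D. Goldfeld, \emph{Modular forms, elliptic curves and the $ABC$-conjecture}, A panorama of number theory or the view from Baker's garden, Cambridge University Press, 2002, pp.~128--147.

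\bibitem{HS} M. Hausman and H. N. Shapiro, \emph{On the mean square distribution of primitive roots of unity}, Comm. Pure Appl. Math. \textbf{26} (1973), 539--547.

\bibitem{Iwaniec} H. Iwaniec, \emph{Spectral methods of automorphic forms}, second ed., American Mathematical Society, 2002.

\bibitem{KNS} I. Khayutin, P. D. Nelson, and R. S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

\bibitem{KimLee} T. Kim and J. Lee, \emph{Fixed denominator central limit theorems}, arXiv:2612.32020.

\bibitem{KP} T. G. Kurtz and P. Protter, \emph{Weak limit theorems for stochastic integrals and stochastic differential equations}, Ann. Probab. \textbf{19} (1991), 1035--1070.

\bibitem{LeJan} Y. Le Jan, \emph{The central limit theorem for the geodesic flow on noncompact manifolds of constant negative curvature}, Duke Math. J. \textbf{74} (1994), 159--175.

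\bibitem{LeeSun} J. Lee and H.-S. Sun, \emph{Dynamics of continued fractions and distribution of modular symbols}, arXiv:1902.06277.

\bibitem{Manin72} Yu. I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 19--66.

\bibitem{Manin06} Yu. I. Manin, \emph{Iterated integrals of modular forms and noncommutative modular symbols}, Algebraic geometry and number theory, Progr. Math., vol.~253, Birkh\"auser, 2006, pp.~565--597.

\bibitem{MR} N. Matthes and M. S. Risager, \emph{The distribution of Manin's iterated integrals of modular forms}, arXiv:2204.10343.

\bibitem{MazurRubin} B. Mazur and K. Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, arXiv:1910.12798.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. \textbf{123} (1986), 311--333.

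\bibitem{MMS} N. Moshchevitin, B. Murphy, and I. Shkredov, \emph{On Korobov bound concerning Zaremba's conjecture}, arXiv:2212.14646.

\bibitem{Nelson} P. D. Nelson, \emph{Quantum variance on quaternion algebras, I}, arXiv:1601.02526.

\bibitem{Nordentoft} A. C. Nordentoft, \emph{Central values of additive twists of cuspidal $L$-functions}, J. Reine Angew. Math. \textbf{776} (2021), 255--293.

\bibitem{PR} Y. N. Petridis and M. S. Risager, \emph{Arithmetic statistics of modular symbols}, Invent. Math. \textbf{212} (2018), 997--1053.

\bibitem{Selberg} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math., vol.~VIII, American Mathematical Society, 1965, pp.~1--15.

\bibitem{Shimizu} H. Shimizu, \emph{Theta series and automorphic forms on $GL_2$}, J. Math. Soc. Japan \textbf{24} (1972), 638--683.

\bibitem{Shkredov} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021), 182--211.

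\bibitem{Zhang} X. Zhang, \emph{Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture}, arXiv:2605.02518.

\end{thebibliography}

\end{document}
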